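\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\title{Point Location in $d$-Dimensional Triangulations\\
with Space Exponent $O(\sqrt d\log^3 d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Point location in a planar triangulation takes logarithmic time and linear
space, and it can be made to adapt to an unknown query distribution. In higher
dimensions, the known structures with polylogarithmic query time have space
bounds whose exponent grows linearly with the dimension.

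We show that a much smaller exponent suffices. For every fixed $d$, every
triangulation of $\R^d$ with $n$ simplices has a point location structure of
size $n^{O(\sqrt d\log^3 d)}$ that answers each query in $O(\log n)$ expected
time. The coordinates are arbitrary real numbers, the queries use only
point-hyperplane comparisons, and the structure can be made statically optimal.
The proof builds a small structure for each query distribution by an entropy
argument, and then removes the dependence on the distribution.
\end{abstract}

\section{Introduction}

We ask how much space is needed to locate a point among $n$ simplices with
disjoint interiors in $\R^d$ in logarithmic time. The question concerns the
worst case, but our answer goes through structures that are tuned to a query
distribution. We begin with the background on both topics.

\subsection{History in low dimensions}

In the plane, linear space and $O(\log n)$ query time can be achieved
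together~\cite{Kir}. If the query distribution is known, a \emph{biased}
structure reduces the expected time to the order of the entropy of the
answer~\cite{AMMW}. Iacono and Mulzer~\cite{IM} obtained this bound without
knowing the distribution, a property called \emph{static optimality}. Cheng and
Lau~\cite{CL} gave self-adjusting structures for more general planar
subdivisions. For convex subdivisions of $\R^3$, near-linear space suffices for
$O(\log^2 n)$ query time~\cite{PT,GT}.

\subsection{History in higher dimensions}

These methods rely on planarity, either of the subdivision or of its
cross-sections. For $d\ge4$, the standard solution extends every facet to a
hyperplane and searches the arrangement~\cite{Cla87,Mei,Cha}. This takes
$O(\log n)$ time and $O(n^d)$ space, and it makes no use of disjointness.
Paterson and Yao~\cite{PY} used disjointness to obtain binary space partitions
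of size $O(n^{d-1})$. For the Voronoi diagram of $n$ sites, Clarkson's
structure~\cite{Cla88} has size $O(n^{\lceil d/2\rceil+\eps})$. We know of no
published bound for general triangulations with polylogarithmic query time and
a space exponent sublinear in $d$.

\subsection{Creating a structure with a smaller exponent}

We obtain the exponent $O(\sqrt d\log^3 d)$; see Theorem~\ref{thm:pl}. The
result bounds space and query time. We do not bound the preprocessing time, and
the constant factors that depend on $d$ come from a compactness argument.

Fix a query distribution. A test on the query has a cost, the entropy of its
outcome, and a gain, the information that it gives about the answer. The total
gain in a search tree is at most $\log n$. Thus, if every test gains an $\eta$
fraction of its cost, most queries end in a set of $n^{O(1/\eta)}$ leaves.
Cuttings give $\eta$ of order $1/d$. We want $\eta$ close to $1/\sqrt d$.

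Consider the hyperplanes that separate one simplex from all the others, and
suppose that they span a space of dimension $r$. If $r$ is small, we project the
query to about $r$ dimensions and obtain a ratio of about $1/r$. If $r$ is
large, we show that the queries in the simplex lie close to a flat of
codimension $r$, and that this yields a ratio of about $r/d$. The two cases
balance at $r=\sqrt d$.

Both cases need the distribution to be regular in a certain sense, mainly
because real coordinates can involve arbitrarily many scales. When it is not
regular, we make a guess that simplifies the relevant part of the simplex. A
simplex can be simplified only a bounded number of times, so a query can afford
to try all guesses.

Several ingredients come from elsewhere. Isotropic position was used for point
location in arrangements by Kane, Lovett and Moran~\cite{KLM}. The best ratio of
gain to cost is the strong data processing constant~\cite{AG,AGKN}. The balance
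at $\sqrt d$ resembles the disjointness protocol of Babai, Frankl and
Simon~\cite{BFS}; see~\cite{AJW} for data structures derived from such
protocols. Our grouping of linear forms by scale recalls the layers of Vavasis
and Ye~\cite{VY}. The sampling step in Lemma~\ref{lem:high} is a version of
Aaronson's theorem that a quantum state can be learned from few
measurements~\cite{Aar}.

\section{Notation}

Fix $d\ge2$, assume $n\ge2$, and let $D:=d+1$. Constants in $O(\cdot)$ may
depend on $d$, except in exponents. Constants in $\lesssim$ and $\gtrsim$ are
absolute. We write $\log$ for $\log_2$, and $H$, $I$ and $\KL$ for entropy,
mutual information and relative entropy, in bits. Set
\[
\eta:=\frac{c}{\sqrt D\log^3D},
\]
where $c\le1/14$ is a sufficiently small positive absolute constant.

We identify $q\in\R^d$ with $(q,1)\in\R^D$. The given simplices, which may be
unbounded, become simplicial cones $\sigma_1,\dots,\sigma_n$ with disjoint
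interiors. A \emph{form} is a linear function on $\R^D$.

\begin{definition}
A \emph{sample} is a probability distribution on a finite set of points
$x=(q,1)$, each of positive probability, such that any $D$ or fewer are linearly
independent and each lies in the interior of a cone $\sigma_a$. We call $a=a(x)$
the \emph{label} of $x$.
\end{definition}

\begin{definition}
A \emph{search tree} has three kinds of nodes. At a \emph{test node}, the signs
of $O(1)$ forms at the query select at most one child to visit. At a
\emph{guess node}, the query visits all of the $O(1)$ children. A \emph{leaf}
stores a label. The tree \emph{finds} $x$ if $x$ visits a leaf that stores
$a(x)$.
\end{definition}

Our main theorem provides a small biased structure.

\begin{theorem}\label{thm:main}
For every sample there is a search tree with $O(n^{9/\eta})$ nodes, depth
$O(\log n)$ and $O(1)$ guess nodes on each path that finds a random point of the
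sample with probability at least $5/8$.
\end{theorem}

Any query in such a tree takes $O(\log n)$ time. A random unit vector $x$ is
\emph{isotropic} if $\E\,u(x)^2=|u|^2/D$ for all forms $u$. In that case,
\begin{equation}\label{eq:iso}
\Pr[u(x)\ne0]\ge1/D\qquad\text{for every form }u\ne0.
\end{equation}
Apart from textbook facts, we use the following results.
\begin{enumerate}
\item[(T1)] If a random nonzero vector $x$ satisfies $\Pr[x\in V]<\dim V/D$ for
every proper nonzero subspace $V$, then $x/|x|$ is isotropic for some inner
product on $\R^D$~\cite[Section~5]{Kla}; see also~\cite{Bar,For}.
\item[(T2)] If $X$ and $W$ take finitely many values, their joint law can be
realized as $W=f(X,R)$, with $R$ independent of $X$ and
$H(W\mid R)\le I(X;W)+\log(I(X;W)+1)+4$~\cite[Theorem~1]{LE}.
\item[(T3)] Independent bounded random symmetric matrices $X_i$ satisfy
$\E\tr\exp(\sum_iX_i)\le\tr\exp(\sum_i\ln\E\,e^{X_i})$~\cite[Lemma~3.4]{Tro}.
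\end{enumerate}

\section{The biased structure}

Fix a sample. Shrink the cones slightly, so that they still contain their sample
points and any two meet only at the origin.

\subsection{Description of the structure}

We build the tree from the top. Each node owns a subset of the sample, with the
conditional distribution, and its children partition this subset. At a test node
the partition is determined by the signs. At a guess node it is arbitrary, and
it may depend on the labels. A sample point therefore has its \emph{own path},
which is one of the paths that it visits as a query. A test $f$ at a node is
\emph{efficient} if
\[
I(a;f)\ge1+\eta H(f).
\]

Each node also has a \emph{frame}: a list of forms $g_1,\dots,g_N$ that are
positive on its points. The frame of the root consists of the last coordinate.
Let $K$ be the open cone on which all $g_i$ are positive. For each label $a$ at
the node, choose a minimal face of $\sigma_a$ that meets $K$, and let $L_a$ be
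its linear span. This choice is kept until the frame changes. The convex set
$L_a\cap K$ meets the face and avoids its relative boundary, so it lies in the
face. Hence
\begin{equation}\label{eq:disj}
L_a\cap K\ne\emptyset,\qquad L_a\cap L_b\cap K=\emptyset\quad(a\ne b).
\end{equation}

Let $0<\eps<1$. Join $g_i$ and $g_j$ if $g_i/g_j$ varies by a factor of at most
$1+\eps$ over the points of the node. The components of this graph are the
\emph{classes}. Given an inner product, call a point $x$ \emph{near} if some
$\hat x\in L_{a(x)}$ satisfies
\[
|\hat x-x|\le\eps|x|\qquad\text{and}\qquad
|g_i(\hat x)-g_i(x)|\le\eps g_i(x)\quad\text{for all }i.
\]

\begin{definition}
A sample with a frame is \emph{$(\eps,p)$-regular} if the following hold.
\begin{enumerate}
\item[(R1)] Every label has probability less than $p$.
\item[(R2)] For all $g_i,g_j$ in different classes and all positive numbers
$\theta_1,\dots,\theta_n$, we have
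$\Pr[\theta_{a(x)}\le g_i(x)/g_j(x)\le2\theta_{a(x)}]<p$.
\item[(R3)] For every inner product, $\Pr[x\text{ is not near}]<p$.
\end{enumerate}
\end{definition}

Most of our work goes into the next lemma, which is proved in
Section~\ref{sec:main}.

\begin{lemma}\label{lem:test}
For every $N$ there are $\eps,p\in(0,1)$ such that every $(\eps,p)$-regular
sample with a frame of at most $N$ forms has an efficient test. The numbers
$\eps$ and $p$, and a bound on the number of forms in the test, depend only on
$D$ and $N$.
\end{lemma}

Two tools handle the nodes that are not regular. The first replaces intervals
that depend on the label by a common interval. Let $\rho$ be a quotient of two
forms that are positive at a node. Suppose that each label $a$ has an open
interval $J_a$ that contains $\rho(x)$ for all its points $x$ at the node. Call
the node, or a descendant, \emph{finished} if one bounded open interval contains
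all its values of $\rho$ and lies in $J_a$ for all its labels.

\begin{lemma}\label{lem:interval}
Such a node can be made either an efficient test node, or a guess node whose
finished children have total probability at least $1/2$.
\end{lemma}

\begin{proof}
Cutting at quantiles of $\rho$ divides the points into at most $127$ blocks,
each of which has a single value of $\rho$ or probability at most $1/64$. A
block is \emph{bad} for $a$ if it has values both inside and outside $J_a$. At
most two blocks are bad for $a$, and their total probability is at most $1/32$.

Suppose that, with probability at least $1/2$, the block of $x$ is not bad for
$a(x)$. Guess the block and whether this event occurs. The children in which it
occurs are finished.

Otherwise, let $f$ be the block. The event that $f$ is bad for $a$ has
probability more than $1/2$, but would have probability at most $1/32$ if $f$
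and $a$ were independent. Thus $I(a;f)\ge\frac12\log32-1=\frac32$. Since
$H(f)\le7$ and $\eta\le1/14$, the test is efficient.
\end{proof}

An \emph{interval search} applies Lemma~\ref{lem:interval} repeatedly until a
finished node is reached. The second tool separates a point that is not near
from its subspace $L_a$.

\begin{lemma}\label{lem:sep}
Fix a frame of size $N=O(1)$ and an inner product. We can cover
$\R^D\setminus\{0\}$ by $O(1)$ open cones $C$, each defined by the positivity of
fewer than $2D$ forms, one of which is called $g_0$, so that the following
holds. For each $C$ and $a$ there is a list of $O(1)$ combinations
$\varphi=\sum_{i=0}^N\alpha_ig_i$, all nonpositive on $L_a\cap C$. If $x\in C$
has label $a$ and is not near, then one of them satisfies
\[
\varphi(x)\ge\frac\eps2\max_{0\le i\le N}|\alpha_i|g_i(x)>0.
\]
\end{lemma}

\begin{proof}
Use orthonormal coordinates. Let $g_0$ be a coordinate or its negative, and
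confine the quotient of each other coordinate by $g_0$ to an open interval of
length $\eps/\sqrt D$. Then $O(1)$ such cones suffice. If $x,x'$ lie in the
closure $\bar C$ and $g_0(x)=g_0(x')$, then $|x-x'|\le\eps|x|$.

Let $\Pi\subset\R^N$ be the image of $L_a\cap\bar C\cap\{g_0=1\}$ under
$(g_1,\dots,g_N)$. It is a polytope with $O(1)$ vertices. If it is empty, take
$\varphi=g_0$. Otherwise, let $B$ be the box whose $i$th side has the endpoints
$(1\pm\eps)g_i(x)/g_0(x)$. As $x$ is not near, $0\notin B-\Pi$. Some inner facet
normal $\alpha=(\alpha_1,\dots,\alpha_N)$ of $B-\Pi$ is therefore positive on
$B-\Pi$. The normal fan of $B-\Pi$ does not depend on $x$, so there are $O(1)$
choices for $\alpha$.

Set $\alpha_0:=-\max_{z\in\Pi}\alpha\cdot z$. Then $\varphi\le0$ on $L_a\cap C$
and $\varphi(x)>\eps s$, where $s:=\sum_{i\ge1}|\alpha_i|g_i(x)>0$. Let
$s_0:=|\alpha_0|g_0(x)$. If $s\ge s_0/2$, we are done. If not, $\varphi(x)>0$
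forces $\alpha_0>0$, and $\varphi(x)\ge s_0-s>s_0/2$.
\end{proof}

At a node that is not inside an interval search, we use the first of the
following rules that applies.
\begin{enumerate}
\item If (R1) fails for a label, guess whether $x$ has this label. If so, the
guess is \emph{successful}, and the child is a leaf that stores the label.

\item If (R2) fails, cover $[1,2]$ by $O(1)$ open intervals with endpoint ratio
$1+\eps$. Guess whether the event in (R2) occurs and, if so, an interval that
contains $g_i(x)/(\theta_{a(x)}g_j(x))$. After such a successful guess, perform
an interval search for $g_i/g_j$. At its end, $g_i$ and $g_j$ are in the same
class.

\item If (R3) fails for an inner product, guess whether $x$ is not near. The
guess is successful if it is not. In this case the guess also specifies the cone
$C$, the position of $\varphi$ in the list for $a(x)$, and an index $j$
maximizing $|\alpha_j|g_j(x)$. For each $i\ne j$ it further specifies an
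interval that contains
\[
\frac{|\alpha_i|g_i(x)}{|\alpha_j|g_j(x)},
\]
from a fixed cover of $[0,1]$ by $O(1)$ open intervals of length $\eps/(2N+2)$.
For each label, this confines $g_i/g_j$ to an open interval (all of $\R$ if
$\alpha_i=0$). Perform interval searches for these $N$ quotients. Then add to
the frame the forms that define $C$ and the $2N$ forms that express the
resulting common intervals.

\item Otherwise, use the test from Lemma~\ref{lem:test}.
\end{enumerate}

\subsection{Initial analysis of the structure}

First, the frames remain small. Let $K'$ be the new cone after a success of
Rule~3, and let $a$ be a label that is still present, with its combination
$\varphi$. At a sample point with this label,
$\varphi/(|\alpha_j|g_j)\ge\eps/2$. Anywhere in $K'$, each term of this quotient
differs from its value at the sample point by less than $\eps/(2N+2)$. Thus
$\varphi>0$ on $K'$, and $K'$ misses $L_a$. The number of faces of $\sigma_a$
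that meet the cone of the frame has decreased.

Consequently, Rule~3 succeeds at most $2^D$ times on any path. Each success
increases the frame size from $N$ to at most $3N+2D$. The frame size is thus
bounded by a function of $D$ alone, independently of $\eps$ and $p$. We choose
$\eps$ and $p$ from Lemma~\ref{lem:test} for this bound.

\begin{lemma}\label{lem:account}
The tree is finite. In expectation, the own path of a random sample point has at
most $\log n$ test nodes and $O(1)$ guess nodes. The leaf at its end has entropy
at most $(\log n)/\eta+O(1)$.
\end{lemma}

\begin{proof}
Consider the tree up to any finite depth. While the frame is unchanged, classes
can only merge as we descend, so Rule~2 succeeds at most $N$ times per frame.
Each path therefore has $O(1)$ successful guesses and $O(1)$ interval searches.
Every guess node succeeds, or finishes an interval search, with conditional
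probability at least $\min(p,1/2)$. Hence the expected number of guess nodes is
$O(1)$, and they contribute $O(1)$ to the entropy of the path.

Let $\Pr[v]$ be the probability of the points owned by $v$, and let $f_v$ be the
test at $v$. Summing over the test nodes, the chain rule gives
\[
\sum_v\Pr[v]\bigl(1+\eta H(f_v\mid v)\bigr)\le\sum_v\Pr[v]\,I(a;f_v\mid v)
\le H(a)\le\log n.
\]
This proves the other two bounds. Since the bounds do not depend on the depth
and every point has positive probability, the tree is finite.
\end{proof}

\subsection{Technical lemmas}

We now study distributions that have no good test. Let $x$ be an isotropic unit
vector with law $\mu$, and let $\Phi$ be a random variable correlated with $x$.
A \emph{channel} is a random variable $W$ with finitely many values that is
generated from $x$ and fresh randomness. The pair $(x,\Phi)$ is \emph{opaque} if
\[
I(\Phi;W)\le\eta\,I(x;W)\qquad\text{for every channel }W.
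\]
Let $\nu$ be the law of $\Phi$. Suppose that reweighting by a bounded density
$h(x)$ changes the two laws to $\mu'$ and $\nu'$. For an opaque pair,
\begin{equation}\label{eq:kl}
\KL(\nu'\|\nu)\le\eta\,\KL(\mu'\|\mu).
\end{equation}
Indeed, let $W$ be a bit with $\Pr[W=1\mid x]=\delta h(x)$. Then
$I(\Phi;W)\ge\delta\,\KL(\nu'\|\nu)$ and
$I(x;W)=\delta\,\KL(\mu'\|\mu)+o(\delta)$ as $\delta\to0$.

The first lemma handles large codimension.

\begin{lemma}\label{lem:high}
Let $\Lambda$ be a random subspace that contains $x$ almost surely. If
$(x,\Lambda)$ is opaque, then $\E\codim\Lambda\lesssim1+\eta D\log^3D$.
\end{lemma}

\begin{proof}
Let $\tau:=\E\codim\Lambda/D$. We first choose a norm in which every fixed
vector is far from $\Lambda$ on average. Then we find a random vector that is
close to $\Lambda$ but reveals little about $x$.

\emph{Choosing the norm.} For a positive semidefinite quadratic form $\Gamma$,
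let $\Gamma_\Lambda(z):=\inf_{v\in\Lambda}\Gamma(z-v)$. This is a quadratic form
between $0$ and $\Gamma$ that vanishes on $\Lambda$. It is upper semicontinuous
in $\Gamma$. For positive definite $\Gamma$, it is continuous in $\Gamma$ and
satisfies $\tr(\Gamma^{-1}\Gamma_\Lambda)=\codim\Lambda$.

For $\delta>0$, map $\Gamma$ to $\E\,\Gamma_\Lambda+\delta\,\Id$, scaled to have
trace $1$. This map preserves the compact convex set
$\{\tr\Gamma=1,\ \Gamma\succeq\frac{\delta}{1+\delta D}\Id\}$. Brouwer's theorem
gives a solution of $\E\,\Gamma_\Lambda+\delta\,\Id=s\Gamma$. Multiplying by
$\Gamma^{-1}$ and taking traces shows that $s\ge\tau$. Let $\delta\to0$ along a
sequence for which these solutions converge. By semicontinuity and Fatou's
lemma, the limit $\Gamma$ has trace $1$ and satisfies
$\E\,\Gamma_\Lambda\succeq\tau\Gamma$.

Equip $\R^D/\ker\Gamma$ with the norm $\sqrt\Gamma$. On this space,
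$\Gamma_\Lambda$ is given by a symmetric operator $R_\Lambda$ with
\[
0\preceq R_\Lambda\preceq\Id,\qquad\E R_\Lambda\succeq\tau\,\Id,\qquad
R_\Lambda x=0.
\]
Take a $(1/D)$-net of its unit sphere with at most $(3D)^D$ points.

\emph{Reducing the information.} From now on, condition on the event
$G=\{x\notin\ker\Gamma\}$. The symbols $\mu$ and $\nu$ still denote the
unconditioned laws, and $\mu(G)\ge1/D$ by~\eqref{eq:iso}. For a channel $Z$ with
values in the net, let $\mu_Z$ and $\nu_Z$ be the laws of $x$ and $\Lambda$
given $Z$. Define
\[
\mathrm{cost}(Z):=\E\,\KL(\mu_Z\|\mu)=I(x;Z)+\log\frac1{\mu(G)},\qquad
\mathrm{err}(Z):=\E\langle Z,R_\Lambda Z\rangle.
\]
Normalizing $x$ and rounding it to the net gives a channel with cost at most
$\log D+D\log3D$ and error at most $1/D^2$.

Let $h:=\lfloor1/(2\eta)\rfloor$. Given $Z$, draw $\Lambda_1,\dots,\Lambda_h$
independently from $\nu_Z$, using fresh randomness. Let $Z'$ be a net point that
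minimizes $\sum_i\langle Z',R_{\Lambda_i}Z'\rangle$. By~\eqref{eq:kl},
\[
I(x;Z')\le I(Z;\Lambda_1,\dots,\Lambda_h)\le h\,\E\,\KL(\nu_Z\|\nu)
\le\mathrm{cost}(Z)/2.
\]
Hence $\mathrm{cost}(Z')\le\mathrm{cost}(Z)/2+\log D$.

To bound the error, condition on $Z$, let $\bar R:=\E[R_\Lambda\mid Z]$, and let
$\theta>0$. Since $e^{-\theta R}\preceq\Id-(1-e^{-\theta})R$ for
$0\preceq R\preceq\Id$, we have
$\ln\E\,e^{-\theta R_{\Lambda_i}}\preceq-(1-e^{-\theta})\bar R$. Apply (T3) to
the constant matrix $h(1-e^{-\theta})\bar R$ and the matrices
$-\theta R_{\Lambda_i}$. With Jensen's inequality, this gives
\[
\E\,\lambda_{\max}\Bigl(h(1-e^{-\theta})\bar R-\theta\sum_iR_{\Lambda_i}\Bigr)
\le\ln D.
\]
Evaluate this matrix at $Z'$, use that $Z$ was a candidate in the minimization,
and average over $Z$. Since $Z'$ is independent of $\Lambda$ given $Z$, and
$\theta/(1-e^{-\theta})\le1+\theta$, we obtain
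\[
\mathrm{err}(Z')\le(1+\theta)\Bigl(\mathrm{err}(Z)+\frac{\ln D}{\theta h}\Bigr).
\]
Repeat the step $T:=\lceil\log(\log D+D\log3D)\rceil\lesssim\log D$ times, with
$\theta=1/T$. The final channel $Z$ has $\mathrm{cost}(Z)\le2\log D+1$ and
$\mathrm{err}(Z)\lesssim D^{-2}+\eta\log^3D$.

\emph{Conclusion.} For fixed $Z$, the function
$f(\Lambda):=\langle Z,R_\Lambda Z\rangle$ has values in $[0,1]$ and
$\E_\nu f\ge\tau$. The variational formula for relative entropy gives
\[
\KL(\nu_Z\|\nu)\ge-\E_{\nu_Z}f-\ln\E_\nu e^{-f}\ge-\E_{\nu_Z}f+\tau/2.
\]
By~\eqref{eq:kl}, $\tau/2\le\mathrm{err}(Z)+\eta\,\mathrm{cost}(Z)\lesssim
D^{-2}+\eta\log^3D$.
\end{proof}

For small dimension we need the usual cuttings~\cite{Cla87,Mei}, with an
explicit dependence on the dimension.

\begin{lemma}\label{lem:cut}
Given a random form on $\R^j$ and $0<\delta\le1/2$, there is a partition of
$\R^j$ into $(2j/\delta)^{O(j)}$ cells such that, on each cell, the form has
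constant sign with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
The sets of forms that take both strict signs on $j$ given vectors have
VC-dimension $(2j)^{O(1)}$. Take a $\delta$-net for them~\cite{HW} and add the
coordinate forms, for a total of $s=(2j/\delta)^{O(1)}$ forms. Subdivide their
arrangement barycentrically into relatively open simplicial cones. A maximal
cone is determined by a sequence of $j$ hyperplanes and $j$ sides, so there are
at most $(4s)^j$ cones in all. No form of the net takes both strict signs on the
generators of a cone, and the claim follows.
\end{proof}

Let $y_1,\dots,y_m$ be nonzero forms such that, almost surely, all $y_l(x)$ are
nonnegative and at most one is positive. Let $A_l$ be the set on which $y_l$ is
positive and the others vanish, and let $A_0$ be the set on which all vanish.
By~\eqref{eq:iso}, $\mu(A_l)\ge1/D$ for $l\ge1$. In particular, the $y_l$ are
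linearly independent. Let $Y$ be their span. For a form $u$ and
$w\in[0,\infty]^m$, say that $x$ \emph{refutes} $(u,w)$ if
\[
x\in A_0\text{ and }u(x)<0,\qquad\text{or}\qquad
x\in A_l\text{ and }u(x)\ne w_ly_l(x)\text{ for some }l\ge1.
\]

\begin{lemma}\label{lem:low}
Let $t$ be a random index. For each $t$, let $S_t\supseteq Y$ be a space of
forms, and let $P_t$ be an opaque law of $(x,\Phi)$, where $x$ has law $\mu$ and
$\Phi=(u,w)$. Suppose that, almost surely under $P_t$, we have $u\in S_t$ and
$x$ does not refute $\Phi$. Suppose also that, averaged over $t$, the law of $u$
is symmetric about $0$, $\Pr[u\notin Y]\ge1/2$, and $\E\dim(S_t/Y)\le r$, where
$1\le r\le D$. Then $\eta r\log^3D\gtrsim1$.
\end{lemma}

\begin{proof}
Draw $z=(z_1,\dots,z_m)$, with $z_l$ chosen independently from $\mu$ conditioned
on $A_l$, and set
\[
u^z:=u-\sum_l\frac{u(z_l)}{y_l(z_l)}\,y_l.
\]
The map $u\mapsto u^z$ is linear with kernel $Y$. For fixed $\Phi=(u,w)$ and
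independent $x\sim\mu$ and $z$, define
\[
\pi(u):=\Pr[u^z(x)\ne0],\qquad
\kappa(\Phi):=\Pr[u^z(x)\ne0\text{ and }x\text{ refutes }\Phi].
\]
By~\eqref{eq:iso}, $\pi(u)\ge1/D$ for $u\notin Y$. Hence, for some
$\pi_0\ge1/D$, the symmetric set $\cC:=\{u:\pi_0\le\pi(u)<2\pi_0\}$ has averaged
probability $\alpha\gtrsim1/\log D$. Writing $\E[X;A]$ for $\E[X\mathbf 1_A]$,
we claim that
\begin{equation}\label{eq:half}
\E[\kappa(\Phi);u\in\cC]\ge\tfrac12\E[\pi(u);u\in\cC]\ge\alpha\pi_0/2.
\end{equation}
On $A_0$ we have $u^z(x)=u(x)$, and the factor $1/2$ comes from the symmetry of
$u$. On $A_l$, the condition $u^z(x)\ne0$ says that $u/y_l$ has different values
at $x$ and $z_l$. At least one of them differs from $w_l$, and $x$ and $z_l$ are
exchangeable given $x\in A_l$. This proves~\eqref{eq:half}.

\emph{Choosing a subspace.} Let $\lambda:=\alpha/(16r)$. By~\eqref{eq:half} and
averaging, we can fix a $t$ with
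\[
\E_t[\kappa(\Phi);u\in\cC]>\frac{\pi_0}4P_t(u\in\cC)+2\pi_0\lambda\dim(S_t/Y).
\]
Choose a subspace $V$ between $Y$ and $S_t$ that maximizes
$P_t(u\in\cC\cap V)-\lambda\dim(V/Y)$. The maximum exists by upper
semicontinuity. Call $\Phi$ \emph{good} if $u\in\cC\cap V$. Maximality gives
\begin{equation}\label{eq:stable}
P_t(\Phi\text{ good},\ u\notin V')\ge\lambda\dim(V/V')\qquad
\text{for }Y\subseteq V'\subseteq V,
\end{equation}
and also $P_t(u\in\cC\setminus V)\le\lambda\dim(S_t/Y)$. Since $\kappa<2\pi_0$
on $\cC$,
\begin{equation}\label{eq:eighth}
\E_t[\kappa(\Phi);\text{good}]>\frac{\pi_0}4P_t(u\in\cC)\ge\frac b8,\qquad
\text{where }b:=\E_t[\pi(u);\text{good}].
\end{equation}
In particular $V\ne Y$, and~\eqref{eq:stable} gives $b\ge\lambda/D$. For fixed
$x$ and $z$, let $\beta=\beta(x,z)$ be the probability that a fresh $\Phi$ from
$P_t$ is good and has $u^z(x)\ne0$. Its mean is $b$. By~\eqref{eq:stable},
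either $\beta=0$ or $\beta\ge\lambda$.

\emph{The channel.} Draw $z$ and $s:=\lceil4(1+\ln D)/\lambda\rceil$ independent
copies of $\Phi$. They are public, and we define a channel $W$ for each of their
values. Given $x$, let $V'$ be spanned by $Y$ and by the forms $u$ of the good
copies with $u^z(x)=0$. Let $j:=\dim(V/V')$. If $\beta=0$ or
$j>2\beta/\lambda$, then $W$ is the empty string.

For fixed $x,z$ with $\beta>0$, this happens with probability at most $1/2$. To
see this, reveal the copies one by one. While the current codimension $j$
exceeds $2\beta/\lambda$, the next copy lowers it with probability at least
$\lambda j-\beta\ge\lambda j/2$, by~\eqref{eq:stable}. The expected number of
copies needed is at most $\sum_{j=1}^D2/(\lambda j)\le s/2$.

In the remaining case, $W$ first lists the index $l$ with $x\in A_l$ and the
good copies with $u^z(x)\ne0$. These data determine $V'$. The map
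$u\mapsto u^z(x)$ is a linear function on $V/V'$. Together with $y_l(x)$, where
$y_0:=0$, it defines a point $\xi(x)\in\R^{j+1}$. Whether $x$ refutes a good
$\Phi$ is decided by the sign of a form in $\xi(x)$: this is $u(x)=u^z(x)$ for
$l=0$, and
\[
u(x)-w_ly_l(x)=u^z(x)+\Bigl(\frac{u(z_l)}{y_l(z_l)}-w_l\Bigr)y_l(x)
\]
for $l\ge1$. (If $w_l=\infty$, then $x$ always refutes $\Phi$. In this case, and
if $\Phi$ is not good, use the zero form.) Apply Lemma~\ref{lem:cut} to this
random form with $\delta=\lambda/16$. The string $W$ ends with the cell that
contains $\xi(x)$.

\emph{Its cost.} Use an alphabet of size $D^{O(1)}$. For fixed $x,z$, the list
has expected length at most $s\beta$. The rest of a nonempty string has length
$\lesssim j+1\lesssim\beta/\lambda\le s\beta$. The expected length of $W$ is
thus $\lesssim sb$, and $sb\ge1/D$. A nonnegative integer with mean at most
$\ell$ has entropy at most $\ell\log(e+e/\ell)$. Adding the entropies of the
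length and of the symbols, we get $H(W)\lesssim sb\log D$.

\emph{Its gain.} Fix the public variables and a point $x$ with nonempty output.
Consider the good $\Phi$ that $x$ refutes. Except for a set of probability at
most $\lambda/16\le\beta/16$, they are refuted by every point with the same
output, so their conditional probability given this output is zero. A law that
gives probability zero to a set of prior probability $q$ has relative entropy at
least $q$. Averaging over $x$ and the public variables, and
using~\eqref{eq:eighth}, we find that the mean of $I(\Phi;W)$ is at least
$\frac12(b/8-b/16)=b/32$.

Since $P_t$ is opaque, $b\lesssim\eta sb\log D$. Finally,
$s\lesssim r\log^2D$.
\end{proof}

\subsection{Main theorem}\label{sec:main}

We first find a noisy test with a small gain. A \emph{$k$-channel} is a channel
with at most $k$ values whose conditional probabilities are all at least $1/k$
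and depend only on the signs of at most $k$ forms.

\begin{lemma}\label{lem:weak}
For every $N$ there is a $k\ge2$ such that every $(1/k,1/k)$-regular sample with
a frame of at most $N$ forms has a $k$-channel $W$ with
$I(a;W)\ge\eta I(x;W)+1/k$.
\end{lemma}

\begin{proof}
Suppose that there is a counterexample for every $k$. We let $k\to\infty$ and
pass to subsequences freely. For $k>D$, every point has probability less than
$1/D$, by (R1). General position and (T1) let us choose coordinates, and rescale
the points, so that $x$ is an isotropic unit vector. Rescaling does not affect
signs, quotients or nearness. By (R3), $x$ is near with probability $1-o(1)$.

We may assume that the number $m$ of classes is constant. Choose one form from
each class and scale it to unit length. Call these forms $y_1,\dots,y_m$. On the
sample, each $g_i$ in class $l$ equals a positive multiple of $y_l$ up to a
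factor $(1+1/k)^{\pm N}=1+o(1)$. Let $\mu_a$ be the law of $x$ given its label
$a$, and set
\[
M_a:=\Bigl\{l:\int y_l^2\,d\mu_a\le\frac1{4D}\Bigr\}.
\]

\emph{Step 1: separating forms.} By~\eqref{eq:disj} and Gordan's theorem, each
unordered pair $a\ne b$ has an identity
\[
v_a+v_b+\sum_ic_ig_i=0,
\]
where $v_a$ vanishes on $L_a$, $v_b$ vanishes on $L_b$, and the $c_i\ge0$ are
not all zero. Give class $l$ to $a$ if $l\in M_a\setminus M_b$, to $b$ if
$l\in M_b\setminus M_a$, and to either one otherwise. Let $G_a$ be the sum of
the terms $c_ig_i$ in the classes given to $a$, and define $G_b$ likewise. Then
$u_{ab}:=v_a+G_a$ and $u_{ba}:=v_b+G_b$ satisfy $u_{ab}=-u_{ba}$. They are
nonzero, since $u_{ab}>0$ on $L_a\cap K$ or $u_{ba}>0$ on $L_b\cap K$. Scale the
identity so that $|u_{ab}|=1$.

Let $x$ be near, with label $a$. Then
$u_{ab}(\hat x)=G_a(\hat x)=(1+o(1))G_a(x)$, and also
$u_{ab}(\hat x)=u_{ab}(x)+o(1)$. In particular $G_a(x)\le1+o(1)$. Collecting the
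terms of $G_a$ by class, we obtain
\begin{equation}\label{eq:star}
u_{ab}(x)=\sum_lw_l(a,b)\,y_l(x)+o(1),
\end{equation}
uniformly over all near $x$ with label $a$ and all $b\ne a$. The coefficients
$w_l(a,b)\ge0$ do not depend on $x$, and they vanish for
$l\in M_b\setminus M_a$.

Now let $a=a(x)$, and let $t$ be an independent label with the same law. By
(R1), $a=t$ has probability $o(1)$; in that case put $u_{at}:=0$ and
$w(a,t):=0$. We claim that
\begin{equation}\label{eq:one}
\min\bigl\{(1+w_l(a,t))y_l(x),\ (1+w_{l'}(a,t))y_{l'}(x)\bigr\}\to0
\quad\text{in probability, for }l\ne l'.
\end{equation}
Indeed, both quantities are at most $4$ with probability $1-o(1)$,
by~\eqref{eq:star}. Fix $t$ and $\delta>0$. If both lie in $[\delta,4]$, then
$y_l(x)/y_{l'}(x)$ lies in an interval that depends only on $a$ and has endpoint
ratio $(4/\delta)^2$. By (R2), this has probability $o(1)$, uniformly in $t$.

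\emph{Step 2: passing to the limit.} Let $u:=u_{at}$ and $\Phi:=(u,w(a,t))$. Let
$P_t$ be the law of $(x,\Phi)$ given $t$. The tuple
\[
\bigl(y_1,\dots,y_m,\ x,\ u,\ w(a,t),\ w(t,a),\ \mu_a,\ M_a,\ \mu_t,\ M_t,\
P_t\bigr)
\]
lies in a fixed compact metric space, if we allow the value $\infty$ for the
$w_l$ and give probability measures the weak topology. We may assume that it
converges in law, and we use the same letters for the limit. There, $t$ stands
for $(\mu_t,M_t,P_t)$.

The following properties pass to the limit, as each is expressed by expectations
of continuous functions. The vector $x$ is isotropic and independent of $t$.
Given the rest of the tuple, it has law $\mu_a$. Given $t$, the pair $(x,\Phi)$
has law $P_t$. The sets $M_a$ and $M_t$ are independent. The joint law of $u$,
the two vectors $w$, and $\mu_a,M_a,\mu_t,M_t$ is invariant under exchanging $a$
with $t$ and negating $u$.

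By~\eqref{eq:one}, the limit forms $y_l$ are as required before
Lemma~\ref{lem:low}. By~\eqref{eq:star}, $u(x)\ge0$. If $y_l(x)$ has a positive
limit, then~\eqref{eq:one} makes all other terms of~\eqref{eq:star} tend to
zero, so $u(x)=w_l(a,t)y_l(x)$. Thus $x$ almost surely does not refute $\Phi$.

Next, consider any limit in law of pairs $(x,F_k(a))$, where $F_k$ maps the
labels of the $k$th counterexample to a fixed compact metric space. We claim
that it is opaque. If some channel violated opacity, then by approximation in
$L^1$ so would a channel whose conditional probabilities are continuous and
positive. By lower semicontinuity of mutual information, this channel would
satisfy $I(a;W)-\eta I(x;W)\ge\delta$ in all late counterexamples, for a fixed
$\delta>0$. Approximate its conditional probabilities uniformly by ones that are
constant on the faces of a fixed, fine arrangement of forms. This changes the
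left side by less than $\delta/2$ for every distribution. For large $k$, we
obtain a $k$-channel that the counterexample does not have.

In particular, $(x,(\mu_a,M_a))$ is opaque. So is almost every $P_t$, because by
Skorokhod's representation theorem it is a limit of laws $P_{t_k}$ from the
counterexamples.

\emph{Step 3: the form $u$ is usually not in $Y$.} Let $q_l:=\Pr[l\in M_a]$, and
let $W$ be a bit with $\Pr[W=1\mid x]=y_l(x)^2$. Then $\Pr[W=1]=1/D$, so
$I(x;W)\le H(W)\lesssim(\log D)/D$. Given $l\in M_a$, the probability of $W=1$
is at most $1/(4D)$, so $I(M_a;W)\gtrsim q_l/D$. Opacity gives
$q_l\lesssim\eta\log D$. As $m\le D$ and $c$ is small,
\[
\Pr[M_a\cap M_t\ne\emptyset]\le\sum_lq_l^2\le1/2.
\]
Suppose that $u=\sum_l\gamma_ly_l$. If $l\notin M_a$, then $\mu_a(A_l)>0$. Since
$x\sim\mu_a$ does not refute $\Phi$, we get $\gamma_l=w_l(a,t)\ge0$. Likewise,
$l\notin M_t$ implies $\gamma_l=-w_l(t,a)\le0$. So $\gamma_l=0$ if $l$ is in
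neither set. If $l\in M_t\setminus M_a$, then $\gamma_l=w_l(a,t)=0$ by our
assignment of the classes, and the same holds with $a$ and $t$ exchanged. Since
$|u|=1$, some $l$ must lie in both sets. Hence $\Pr[u\in Y]\le1/2$.

\emph{Step 4: the forms for one label span a small space.} Let $S_t$ be spanned
by $Y$ and the support of $u$ under $P_t$. Let $\Lambda_t$ be the span of the
support of $\mu_t$. We claim that
\begin{equation}\label{eq:dim}
\dim(S_t/Y)\le\codim\Lambda_t.
\end{equation}
In the $k$th counterexample, draw $t$ and then $m+1$ independent points from
$\mu_t$. Take $m+1$ forms, each of which is either some $y_l$ or $u_{bt}$ for an
independent label $b$. Apply~\eqref{eq:star} to $u_{tb}=-u_{bt}$. With
probability $1-o(1)$, the matrix of values of the forms at the points is within
$o(1)$ of a matrix of rank at most $m$. Its entries are bounded, so its expected
squared determinant tends to $0$. In the limit, the determinant vanishes almost
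surely, and by continuity it vanishes on the supports. The restriction of $S_t$
to $\Lambda_t$ therefore has dimension at most $m=\dim Y$. The kernel of this
restriction has dimension at most $\codim\Lambda_t$, which
proves~\eqref{eq:dim}.

The span $\Lambda_a$ of the support of $\mu_a$ has the same law as $\Lambda_t$.
It contains $x$, and $(x,\Lambda_a)$ is opaque. By Lemma~\ref{lem:high}
and~\eqref{eq:dim}, $\E\dim(S_t/Y)\le r$ for some $r\in[1,D]$ with
$r\lesssim\sqrt D$. All assumptions of Lemma~\ref{lem:low} now hold, and it
gives
\[
1\lesssim\eta r\log^3D\lesssim c.
\]
The implied constants do not depend on $c$, so this is false for small $c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Take $k$ from Lemma~\ref{lem:weak}, and choose an integer $T$ with
$T/k\ge\log(T\log k+1)+5$. Set $\eps:=1/k$ and $p:=k^{-T-1}$. Apply
Lemma~\ref{lem:weak} $T$ times in succession, each time to the conditional
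distribution given the earlier outputs. These distributions have the same
support as the original one and density at most $k^T$ with respect to it. They
are therefore $(1/k,1/k)$-regular.

Let $W$ be the sequence of outputs. By the chain rule,
$I(a;W)\ge\eta I(x;W)+T/k$. The law of $W$ given $x$ depends only on the vector
$X$ of signs of at most $k^{T+1}$ forms, and $I(X;W)=I(x;W)\le T\log k$. Write
$W=f(X,R)$ as in (T2), with $R$ independent of $x$. Then
$I(a;W\mid R)\ge I(a;W)$, and so
\[
I(a;W\mid R)-\eta H(W\mid R)\ge T/k-\log(T\log k+1)-4\ge1.
\]
For some value of $R$, the test $f(\cdot,R)$ is efficient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a sample point, consider the number of test nodes on its own path, the
number of guess nodes, and $\log(1/\Pr[v])$ for the leaf $v$ at its end. By
Markov's inequality, with probability at least $5/8$ none of them exceeds eight
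times its bound in Lemma~\ref{lem:account}. Keep only these paths. Each
remaining leaf has probability $\Omega(n^{-8/\eta})$, so there are
$O(n^{8/\eta})$ leaves and $O(n^{8/\eta}\log n)$ nodes. Every point whose own
path remains is found.
\end{proof}

\section{Point location}

We now remove the query distribution. To break ties, we evaluate all signs at
$q^+:=q+(\delta,\delta^2,\dots,\delta^d)$ for infinitesimal $\delta>0$. This
takes constant time per form. A simplex that contains $q^+$ also contains $q$.
Such a simplex exists whenever $q$ is interior to the union of the simplices,
and in particular for every $q$ if they triangulate $\R^d$.

\begin{theorem}\label{thm:pl}
There is an absolute constant $C$ with the following property. For every fixed
$d\ge2$, any $n$ full-dimensional simplices in $\R^d$ with disjoint interiors
have a data structure of size
\[
O\bigl(n^{C\sqrt d\log^3d}\bigr)
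\]
that, given $q\in\R^d$, returns the simplex containing $q^+$ or reports that
there is none. A query takes $O(\log^2n)$ time in the worst case. For every $q$
for which the simplex exists, it takes $O(\log n)$ expected time, over the
random choices of the query algorithm.
\end{theorem}

\begin{proof}
Let $P$ be the point set of any sample, and consider the search trees that
satisfy the bounds of Theorem~\ref{thm:main}. They find only finitely many
different subsets of $P$. By Theorem~\ref{thm:main} and the minimax theorem,
there is a distribution on finitely many trees that finds each point of $P$ with
probability at least $5/8$.

Each point of $P$ defines the set of trees that find it. Let $s=O(n^{9/\eta})$
bound the size of a tree. Which of $j$ given trees find a point is determined by
its label and by the signs of $O(js)$ forms, so there are $O(n(js)^D)$
possibilities. The set system therefore has VC-dimension $O(\log n)$. By the
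theorem of Vapnik and Chervonenkis~\cite{VC}, there is a list of $O(\log n)$
trees such that each point of $P$ is found by at least half of them.

Choose such sets $P_1\subset P_2\subset\cdots$ whose union is dense in the union
of the simplices, and take a list for each. Discard zero forms and scale the
others to unit length. Along a subsequence, the lists have the same shapes,
branching rules and labels, and their forms converge. We store the limit list.

Let $x$ be an interior point of a simplex at which no limit form vanishes. Some
$x'\in\bigcup_iP_i$ has the same label and the same signs on the limit forms.
For large $i$, it lies in $P_i$ and has these signs on the forms of the $i$th
list too. Hence at least half of the limit trees find $x$. This applies to $q^+$
whenever it lies in a simplex.

A query searches the trees in random order and checks each simplex that it
obtains, stopping when one contains $q^+$. Each tree takes $O(\log n)$ time. If
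the simplex exists, the expected number of trees searched is at most two. The
total size is $O(n^{9/\eta}\log n)$.
\end{proof}

The rebuilding argument of Iacono and Mulzer~\cite{IM} makes this structure
statically optimal.

\begin{theorem}
Let $n$ simplices triangulate $\R^d$. Given the structure of
Theorem~\ref{thm:pl} and $O(n)$ additional space, any sequence of $Q$ queries
can be answered online in expected total time
\[
O\Bigl(n+\sum_{a:f(a)>0}f(a)\Bigl(1+\log\frac Q{f(a)}\Bigr)\Bigr),
\]
where $f(a)$ is the number of queries whose answer is $a$.
\end{theorem}

\begin{proof}
Keep the simplices sorted by their query counts, in constant time per query. Let
$\beta:=1/(2d+2)$. After every $\lceil\sqrt n\rceil$ queries, and for each
$s=2,4,16,256,\dots$ up to $n^\beta$, build a structure for the arrangement of
the facet hyperplanes of the $s$ most frequent simplices. It has query time
$O(\log s)$ and can be built, with labeled cells, in $O(s^{d+1})$
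time~\cite{Cha}. Rebuilding thus costs $O(1)$ per query. A query tries these
structures in increasing order and then uses Theorem~\ref{thm:pl}. If its answer
had rank $\rho$ at the last rebuilding, the expected time is $O(1+\log\rho)$.

If $Q\le n^{3/4}$, the total time is $O(n)$. Otherwise, consider the $j$th query
with answer $a$. If $j\ge2\lceil\sqrt n\rceil$, then $a$ had count at least
$j/2$ at the last rebuilding, so $\rho\le2Q/j$. For smaller $j$, we have
$\log n=O(1+\log(Q/j))$. In both cases the expected time is $O(1+\log(Q/j))$.
Summing over $j\le f(a)$ and over $a$ proves the theorem.
\end{proof}

\section{Subdivisions with cells of non-constant size}

Theorem~\ref{thm:pl} does not require the simplices to meet face to face. It
therefore applies to any polyhedral subdivision whose cells can be triangulated,
each on its own, with $n$ simplices in total. It does not apply directly to $n$
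convex cells of unbounded complexity, such as the Voronoi cells of $n$ sites,
because the number of successes of Rule~3 is then no longer bounded by a
constant.

We have not proved a lower bound, but the following example suggests why
$\sqrt d$ appears. In the space of symmetric $r\times r$ matrices, which has
dimension $r(r+1)/2$, the flat $\{X:Xv=y\}$ has codimension $r$ for $v\ne0$. Two
such flats are disjoint as soon as $v\cdot y'\ne v'\cdot y$. Thus a generic
family of these flats, whose codimension is about $\sqrt{2d}$, is pairwise
disjoint. This is the range in which Lemmas~\ref{lem:high} and~\ref{lem:low}
balance. Our proof uses only disjointness, and it remains open whether simplices
that fill all of space allow a smaller exponent. It also remains open whether
the structure of Theorem~\ref{thm:pl} can be built in polynomial time.

\begin{thebibliography}{99}\small

\bibitem{Aar} S.~Aaronson. The learnability of quantum states.
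\emph{Proc. R. Soc. A} 463, 2007.

\bibitem{AG} R.~Ahlswede and P.~G\'acs. Spreading of sets in product spaces and
hypercontraction of the Markov operator. \emph{Ann. Probab.} 4, 1976.

\bibitem{AGKN} V.~Anantharam, A.~Gohari, S.~Kamath, and C.~Nair. On maximal
correlation, hypercontractivity, and the data processing inequality studied by
Erkip and Cover. arXiv:1304.6133, 2013.

\bibitem{AJW} A.~Andoni, S.~Jiang, and O.~Weinstein. A framework for building
data structures from communication protocols. \emph{Proc. STOC}, 2025.

\bibitem{AMMW} S.~Arya, T.~Malamatos, D.~M. Mount, and K.~C. Wong. Optimal
expected-case planar point location. \emph{SIAM J. Comput.} 37, 2007.

\bibitem{BFS} L.~Babai, P.~Frankl, and J.~Simon. Complexity classes in
communication complexity theory. \emph{Proc. FOCS}, 1986.

\bibitem{Bar} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality.
\emph{Invent. Math.} 134, 1998.

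\bibitem{Cha} B.~Chazelle. Cutting hyperplanes for divide-and-conquer.
\emph{Discrete Comput. Geom.} 9, 1993.

\bibitem{CL} S.-W. Cheng and M.-K. Lau. Adaptive planar point location.
\emph{SIAM J. Comput.} 50, 2021.

\bibitem{Cla87} K.~L. Clarkson. New applications of random sampling in
computational geometry. \emph{Discrete Comput. Geom.} 2, 1987.

\bibitem{Cla88} K.~L. Clarkson. A randomized algorithm for closest-point
queries. \emph{SIAM J. Comput.} 17, 1988.

\bibitem{For} J.~Forster. A linear lower bound on the unbounded error
probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.

\bibitem{GT} M.~T. Goodrich and R.~Tamassia. Dynamic trees and dynamic point
location. \emph{SIAM J. Comput.} 28, 1998.

\bibitem{HW} D.~Haussler and E.~Welzl. $\eps$-nets and simplex range queries.
\emph{Discrete Comput. Geom.} 2, 1987.

\bibitem{IM} J.~Iacono and W.~Mulzer. A static optimality transformation with
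applications to planar point location. arXiv:1104.5597, 2011.

\bibitem{KLM} D.~M. Kane, S.~Lovett, and S.~Moran. Generalized comparison trees
for point-location problems. arXiv:1804.08237, 2018.

\bibitem{Kir} D.~Kirkpatrick. Optimal search in planar subdivisions.
\emph{SIAM J. Comput.} 12, 1983.

\bibitem{Kla} B.~Klartag. On nearly radial marginals of high-dimensional
probability measures. arXiv:0810.4700, 2008.

\bibitem{LE} C.~T. Li and A.~El Gamal. Strong functional representation lemma
and applications to coding theorems. arXiv:1701.02827, 2017.

\bibitem{Mei} S.~Meiser. Point location in arrangements of hyperplanes.
\emph{Inform. and Comput.} 106, 1993.

\bibitem{PY} M.~S. Paterson and F.~F. Yao. Efficient binary space partitions for
hidden-surface removal and solid modeling. \emph{Discrete Comput. Geom.} 5,
1990.

\bibitem{PT} F.~P. Preparata and R.~Tamassia. Efficient point location in a
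convex spatial cell-complex. \emph{SIAM J. Comput.} 21, 1992.

\bibitem{Tro} J.~A. Tropp. User-friendly tail bounds for sums of random
matrices. \emph{Found. Comput. Math.} 12, 2012.

\bibitem{VC} V.~N. Vapnik and A.~Ya. Chervonenkis. On the uniform convergence of
relative frequencies of events to their probabilities.
\emph{Theory Probab. Appl.} 16, 1971.

\bibitem{VY} S.~A. Vavasis and Y.~Ye. A primal-dual interior point method whose
running time depends only on the constraint matrix. \emph{Math. Program.} 74,
1996.

\end{thebibliography}
\end{document}
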